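\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\Unif}{\mathrm{Unif}}
\newcommand{\mi}{{-}}
\newcommand{\pl}{{+}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Approximate Duality with the Optimal Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
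Suppose that the inner product of two independent random vectors in $\Z_m^n$ is noticeably biased. How large a rectangle must there be on which it is \emph{constant}? For constant bias, the approximate duality conjecture predicts a rectangle of measure $2^{-O(\sqrt n)}$, while the known consequence of the polynomial Freiman--Ruzsa theorem is $2^{-O(n/\log n)}$. We show that the conjectured exponent $1/2$ is correct. For every fixed modulus $m$ we obtain the following.

\begin{description}
\item[Approximate duality]
Bias $2^{-\ell}$ forces a rectangle of measure $2^{-\sqrt{\ell n}\cdot n^{o(1)}}$ on which the inner product is constant. This is the conjectured bound up to the factor $n^{o(1)}$, which we do not remove.

\item[Matching vector families]
Every matching vector family in $\Z_m^n$ has size at most $2^{n^{1/2+o(1)}}$, improving on $2^{O(n/\log n)}$.
\end{description}
\end{abstract}

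\section{Introduction}

Two sets $A,B\subseteq\F_2^n$ are exactly dual if $\ip{x,y}$ is the same for all $x\in A$ and $y\in B$, and approximately dual if $\ip{x,y}$ is merely biased. Ben-Sasson and Ron-Zewi~\cite{BR15} asked to what extent approximately dual sets must contain large exactly dual subsets. The question arose in the construction of two-source extractors, and was later connected to the log-rank conjecture~\cite{BLR14} and to lower bounds for locally decodable codes~\cite{BDL14}. We use the following formulation, which allows any modulus and any pair of distributions.

\begin{definition}
Let $m\ge2$ and $\omega=\exp(2\pi i/m)$. The bias of two distributions $\mu,\nu$ on $\Z_m^n$ is
\begin{equation*}
\bias(\mu,\nu)=\left|\E_{x\sim\mu,\,y\sim\nu}\,\omega^{\ip{x,y}}\right|\enspace.
\end{equation*}
A rectangle $A\times B$ has measure $\mu(A)\nu(B)$. It is \emph{monochromatic} if $\ip{x,y}$ is constant on it.
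\end{definition}

A monochromatic rectangle of measure $2^{-O(n)}$ always exists, since a single pair will do. The \emph{approximate duality conjecture}, in the form given in Lovett's surveys~\cite{Lov14,Lov17}, asserts that over $\F_2$ a bias of $2^{-\ell}$ forces a monochromatic rectangle of measure $2^{-O(\sqrt{\ell n})}$. To the best of our knowledge, no bound of the form $2^{-n^{1-c}}$ with $c>0$ was known, even for constant bias. We prove two theorems.

\paragraph{Approximate duality:}
The first theorem determines the exponent of $n$.

\begin{restatable}{theorem}{DUALITY}\label{thm:duality}
For every $m\ge2$ there is a constant $C$ such that the following holds for all $n\ge2$ and $\ell\ge1$. If $\mu,\nu$ are distributions on $\Z_m^n$ with $\bias(\mu,\nu)\ge2^{-\ell}$, then there is a monochromatic rectangle $A\times B$ with
\begin{equation*}
\log\frac1{\mu(A)\nu(B)}\le\sqrt{\ell n}\cdot2^{C(\log n)^{2/3}}\enspace.
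\end{equation*}
\end{restatable}

\paragraph{Matching vector families:}
A \emph{matching vector family} of size $t$ consists of vectors $u_1,\dots,u_t$ and $v_1,\dots,v_t$ in $\Z_m^n$ such that $\ip{u_i,v_j}=0$ if and only if $i=j$. Grolmusz~\cite{Gro00} constructed families of superpolynomial size for $m=6$. Such families underlie the constant-query locally decodable codes of subexponential length~\cite{Efr12,DGY11}.

\begin{restatable}{theorem}{MATCHING}\label{thm:mv}
For every $m\ge2$ there is a constant $C$ such that, for all $n\ge2$, the size $t$ of any matching vector family in $\Z_m^n$ satisfies
\begin{equation*}
\log t\le\sqrt n\cdot2^{C(\log n)^{2/3}}\enspace.
\end{equation*}
\end{restatable}

\begin{remark}
A few comments on the two theorems are in order.
\begin{enumerate}
\item The exponent $1/2$ in Theorem~\ref{thm:duality} cannot be lowered (Proposition~\ref{prop:tight}). The conjecture itself has a constant in place of $2^{C(\log n)^{2/3}}$, and we do not prove it in that exact form.
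\item A matching vector code encodes $t$ symbols into $m^n$ symbols. By Theorem~\ref{thm:mv}, for constant $m$ its length is at least $\exp((\log t)^{2-o(1)})$. The bound from~\cite{BDL14} is $t^{\Omega(\log\log t)}$.
\item Both results come from Theorem~\ref{thm:spectrum}, which bounds the number of large Fourier coefficients of a distribution that is not concentrated on any coset.
\end{enumerate}
\end{remark}

\subsection{Related work}

Ben-Sasson, Lovett and Ron-Zewi~\cite{BLR14} showed that the polynomial Freiman--Ruzsa (PFR) conjecture gives a monochromatic rectangle of measure $2^{-O(n/\log n)}$ over $\F_2$ whenever the bias is at least $2^{-\sqrt n}$. Bhowmick, Dvir and Lovett~\cite{BDL14} carried the method over to $\Z_m$, and bounded the size of matching vector families by $2^{O(n/\log n)}$. Both results became unconditional when Gowers, Green, Manners and Tao proved PFR~\cite{GGMT25,GGMT24}. The method repeatedly adds the large spectrum to itself until it almost stops growing, and then applies PFR once. We use this step in Section~\ref{sec:boost}, where it is needed only over a bounded range of scales.

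Our starting point is the probabilistic Bogolyubov lemma with \emph{many summands}, which Gola, Shinkar and Singh~\cite{GSS24}, building on~\cite{AGGS22}, used to self-correct matrix multiplication. They control the large Fourier coefficients of a set of density $\alpha$ by Chang's lemma, and suppress the remaining ones by taking $O(\log(1/\alpha))$ summands. A property of the set then passes to a whole subspace, at a cost exponential in the number of summands. We apply this scheme to the property of being a large Fourier coefficient. Our sets have density $2^{-\Theta(n)}$, and we can afford only $n^{o(1)}$ summands, so most of the work goes into a replacement for Chang's lemma. For recent progress on Bogolyubov's lemma with a fixed number of summands, which we do not use, see~\cite{Fei26,HKL26}.

The replacement rests on Lemma~\ref{lem:growth}, which finds structure as soon as the spectrum grows \emph{slightly} slower than linearly. Its proof borrows the sum and fibre operations and the idea of the ``endgame'' from~\cite{GGMT25,GGMT24}. We organize these operations as in channel polarization~\cite{Ari09}, and the comparison between their two orders is familiar from Reed--Muller codes~\cite{AY20}. The closest statement that we recall is a theorem of Alex Cohen on sets $A\subseteq\F_2^n$ with $|A+A|\le|A|^{2-\eta}$. Our summands are only nearly independent, and we do not use that result. Finally, passing to a spread subset is a standard device~\cite{ALWZ21,KM23}, and the deduction of Theorem~\ref{thm:mv} from Theorem~\ref{thm:duality} follows the rank reduction strategy of~\cite{NW95,BDL14}.

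\subsection{Open problems}

\paragraph{The subpolynomial factor:} Can the factor $2^{C(\log n)^{2/3}}$ in Theorem~\ref{thm:duality} be replaced by a constant, or at least by a power of $\log n$?

\paragraph{Matching vectors beyond the square root:} For $m=6$ Grolmusz's families have only quasi-polynomial size. In view of Proposition~\ref{prop:tight}, an upper bound much below $2^{\sqrt n}$ would seem to require more than the bias of the family.

\section{Preliminaries}

Logarithms are to base $2$. The modulus $m$ is fixed, and implied constants depend only on $m$. Every group below is finite and abelian, is annihilated by $m$, and has order at most $2^N$, where $N\ge256$. These properties pass to subgroups and to character groups. A \emph{coset} means a coset of an arbitrary subgroup. For a distribution $p$ on a group $W$ and a character $\chi\in\widehat W$, we write $\hat p(\chi)=\E_{x\sim p}\,\chi(x)$.

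We write $H$ for Shannon entropy and $I$ for mutual information. We often use the following consequences of the chain rule:
\begin{equation}\label{eq:chain}
I(A;B\mid C,D)\le I(A,C;B,D)\enspace,\qquad H(A\mid B,C)\ge H(A\mid B)-I(A,B;C)\enspace.
\end{equation}

\begin{definition}
A function $g\colon G\to[0,1]$ is \emph{positive definite} if $g(y)=\E_\chi\,\chi(y)$ for some random character $\chi$ of $G$. For an integer $j\ge1$, its $j$-th level set is $\Lambda_j=\{y:g(y)\ge2^{-j}\}$.
\end{definition}

Level sets are symmetric and contain $0$. The restriction of a positive definite function to a subgroup is positive definite. The main example is $g=|\hat p|^2$ on $G=\widehat W$. It is well known that level sets are closed under addition in a statistical sense, and we need this in three forms.

\begin{lemma}\label{lem:closure}
Let $g$ be positive definite and let $j\ge1$.
\begin{enumerate}
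\item[(a)] If $y_1,y_1',\dots,y_k,y_k'$ are independent and uniform in a nonempty set $A\subseteq\Lambda_j$, then $\E\,g\big(\sum_i(y_i-y_i')\big)\ge2^{-2kj}$.
\item[(b)] For every coset $x+V$ we have $|V\cap\Lambda_{2j+1}|\ge2^{-2j-1}|(x+V)\cap\Lambda_j|$.
\item[(c)] Let $K\ge2$ be even, $e=Kj+1$ and $h=\log|\Lambda_j|$. There are exchangeable random variables $Y_1,\dots,Y_K\in\Lambda_j$ whose sum always lies in $\Lambda_e$, such that $H(Y_i)\ge h-e$, and $I(Y_P;Y_{P'})\le e$ for all disjoint index sets $P,P'$. Here $Y_P=(Y_i)_{i\in P}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the uniform distribution on $A$. By Jensen's inequality, the expectation in (a) is
\begin{equation*}
\E_\chi|\hat q(\chi)|^{2k}\ge|\E_\chi\,\hat q(\chi)|^{2k}=\big(\E_{y\in A}\,g(y)\big)^{2k}\ge2^{-2kj}\enspace.
\end{equation*}
Since $g\le1$, the sum in (a) lies in $\Lambda_{2kj+1}$ with probability at least $2^{-2kj-1}$. For (b), take $k=1$ and $A=(x+V)\cap\Lambda_j$, and fix the best value of $y_1'$.

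For (c), take $k=K/2$ and $A=\Lambda_j=-\Lambda_j$. At least a $2^{-e}$ fraction of the tuples in $\Lambda_j^K$ have their sum in $\Lambda_e$. Let $(Y_1,\dots,Y_K)$ be uniform among these tuples. Its entropy is at least $Kh-e$, and each coordinate has entropy at most $h$. Hence $|P|h-e\le H(Y_P)\le|P|h$ for every $P$, which gives both inequalities.
\end{proof}

\subsection{Additive Combinatorics Tools}

The entropic Ruzsa distance is $d[X;Y]=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. The only nontrivial results that we quote are the following two.

\begin{theorem}[Entropic PFR {\cite[Theorem 1.3]{GGMT24}}]\label{thm:pfr}
For any random variables $X,Y$ with values in a finite abelian group annihilated by $m$, there is a subgroup $V$ with $d[X;\Unif(V)]\le O(m^3)\cdot d[X;Y]$.
\end{theorem}

\begin{lemma}[Entropic Balog--Szemer\'edi--Gowers {\cite[Lemma A.2]{GGMT25}}]\label{lem:bsg}
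Let $X,X'$ be jointly distributed in an abelian group, and let $Z=X+X'$. Then
\begin{equation*}
\E_{z\sim Z}\,d[(X\mid Z=z);(X'\mid Z=z)]\le3I(X;X')+2H(Z)-H(X)-H(X')\enspace.
\end{equation*}
\end{lemma}

We use them through the next statement. It places $X$ in a random coset that reveals little about $X$, and in which $X$ has almost full entropy.

\begin{lemma}\label{lem:coset}
There is a constant $C_*=C_*(m)\ge1$ such that the following holds. Let $X,X'$ take values in a group, let $\Omega$ be a further random variable with finite range, and put
\begin{equation*}
\Delta=3I(X;X'\mid\Omega)+2H(X+X'\mid\Omega)-H(X\mid\Omega)-H(X'\mid\Omega)\enspace.
\end{equation*}
Then there is a random coset $\cC$ that always contains $X$ and satisfies
\begin{equation*}
I(X;\cC\mid\Omega)\le C_*\Delta\enspace,\qquad\E\log|\cC|\le H(X\mid\cC,\Omega)+C_*\Delta\enspace.
\end{equation*}
Given $(X,\Omega)$, it may be taken independent of all other variables under consideration.
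\end{lemma}

\begin{proof}
By averaging over the values of $\Omega$, we may assume that $\Omega$ is constant. Let $Z=X+X'$. Then $\Delta=I(X;X')+I(X;Z)+I(X';Z)$, so $I(X;Z)\le\Delta$. Lemma~\ref{lem:bsg} and Theorem~\ref{thm:pfr} give subgroups $V_z$ with $\E_z\,d[(X\mid Z=z);\Unif(V_z)]=O(\Delta)$. For any random variable $Y$ and subgroup $V$,
\begin{equation*}
2d[Y;\Unif(V)]=H(Y\bmod V)+\big(\log|V|-H(Y\mid Y\bmod V)\big)\enspace,
\end{equation*}
and both terms are nonnegative. So $\cC=X+V_Z$ satisfies $H(\cC\mid Z)=O(\Delta)$ and $\E\log|\cC|\le H(X\mid\cC,Z)+O(\Delta)$. The two inequalities follow, because $I(X;\cC)\le I(X;Z)+H(\cC\mid Z)$. For the last assertion, resample $\cC$ from its conditional law given $(X,\Omega)$.
\end{proof}

\section{Dense Cosets in Large Level Sets}

This section shows that if some level set is large compared with its level, then some level set is dense in a coset that is large in the same sense.

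\begin{proposition}\label{prop:dense}
There is $Q_1=2^{O((\log N)^{2/3})}$ such that the following holds for every positive definite $g$. If $M\ge1$ and $\log|\Lambda_j|\ge Q_1Mj$, then there are an integer $J\ge1$ and a coset $\cC$ with
\begin{equation*}
|\cC\cap\Lambda_J|\ge|\cC|^{1/2}\cdot2^{MJ}\enspace.
\end{equation*}
\end{proposition}

We first obtain the exponent $1/(8m)$ in place of $1/2$, and then improve it in Section~\ref{sec:boost}.

\subsection{Structure from sublinear growth}

\begin{lemma}\label{lem:growth}
For every $\eta\in(0,1/2]$ there are an even integer $K\le2^{O(1/\eta^2)}$ and a number $c\ge2^{-O(1/\eta^2)}$ such that the following holds. Let $g$ be positive definite, let $h=\log|\Lambda_j|$, and suppose that
\begin{equation*}
h\ge j/c\qquad\text{and}\qquad\log|\Lambda_{Kj+1}|\le(2K)^{1-\eta}h\enspace.
\end{equation*}
Then some coset $\cC$ satisfies $|\cC\cap\Lambda_{Kj+1}|\ge|\cC|^{1/(8m)}\cdot2^{ch}$.
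\end{lemma}

The rest of this subsection proves the lemma. We set
\begin{gather*}
\rho=\lceil16mC_*\rceil,\qquad r=2^\rho,\qquad\tau=\frac1{24rC_*},\qquad\delta_0=\frac\eta2,\qquad\lambda=\frac{\tau\delta_0}{C_1},\qquad R=r\Big\lceil\frac2\lambda+1\Big\rceil,\\
t_0=\Big\lceil\frac{2(R+3)}\eta\Big\rceil,\qquad K=2^{t_0+R},\qquad c_1=\frac12\Big(\frac{\delta_0}2\Big)^{2/\lambda+1},\qquad c=\frac{\lambda\delta_0c_1}{16mK}\enspace,
\end{gather*}
where $C_1$ is a sufficiently large constant depending only on $r$. Since $r$ and $\tau$ depend only on $m$, we have $\lambda=\Theta(\eta)$, and the stated bounds on $K$ and $c$ hold. Take $Y_1,\dots,Y_K$ from Lemma~\ref{lem:closure}(c). Their error parameter satisfies
\begin{equation}\label{eq:error}
e=Kj+1\le2Kch=\frac{\lambda\delta_0}{8m}\,c_1h\enspace.
\end{equation}

To every word $w$ over $\{\mi,\pl\}$ of length at most $\log K$ we attach a pair $(Z^w,T^w)$, computed from a block of $2^{|w|}$ of the variables $Y_i$. For the empty word, $Z^w$ is a single $Y_i$ and $T^w$ is constant. If $(Z,T)$ and $(Z',T')$ are the pairs for $w$ on two disjoint blocks, we define
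\begin{equation*}
(Z^{w\mi},T^{w\mi})=\big(Z+Z',\,(T,T')\big)\enspace,\qquad(Z^{w\pl},T^{w\pl})=\big(Z,\,(T,T',Z+Z')\big)\enspace.
\end{equation*}
Note that $Z^w$ is always a sum of distinct variables $Y_i$. Put
\begin{equation*}
H_w=H(Z^w\mid T^w)\enspace,\qquad\gamma(w)=H_{w\mi}/H_w\enspace.
\end{equation*}
By exchangeability, these numbers do not depend on the choice of blocks.

\begin{claim}\label{claim:words}
Whenever the words involved have length at most $\log K$,
\begin{equation*}
\text{(i)}\ \ 2H_w-e\le H_{w\mi}+H_{w\pl}\le2H_w,\qquad
\text{(ii)}\ \ H_{w\mi^i}\ge H_w-e,\qquad
\text{(iii)}\ \ H_{w\mi^i\pl}\ge H_{w\pl\mi^i}\enspace.
\end{equation*}
\end{claim}

\begin{proof}
By the chain rule, $H_{w\mi}+H_{w\pl}=H(Z,Z'\mid T,T')$. The two blocks have mutual information at most $e$, which gives (i). For (ii), condition on all blocks but one and use~\eqref{eq:chain}.

For (iii), take pairs $(Z_a,T_a)$ and $(Z_a',T_a')$ for $w$, where $1\le a\le2^i$, all on disjoint blocks. Both sides of (iii) are entropies of $\sum_aZ_a$ conditioned on all the $T_a,T_a'$ and on some further information. On the left this information is $\sum_a(Z_a+Z_a')$. On the right it is the whole list $(Z_a+Z_a')_a$.
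\end{proof}

Next we find a word for which (iii) is nearly an equality. We do so by making the growth rate $\gamma(w)$ locally minimal.

\begin{claim}\label{claim:stable}
There is a word $w$ with $|w|+r\le\log K$ such that $u=H_{w\mi^{r-1}\pl}$ satisfies
\begin{equation*}
u\ge c_1h\qquad\text{and}\qquad H_{w\pl\mi^{r-1}}\ge(1-\tau)u\enspace.
\end{equation*}
\end{claim}

\begin{proof}
By (ii) and~\eqref{eq:error}, $H_{\mi^t}\ge h-2e\ge h/2$ for every $t\le t_0$. The sum of all the $Y_i$ lies in $\Lambda_e$, so (ii) and the choice of $t_0$ give
\begin{equation*}
H_{\mi^{t_0}}\le\log|\Lambda_e|+e\le(2K)^{1-\eta}h+e\le2^{(1-\eta/2)t_0}\cdot h/2\enspace.
\end{equation*}
Hence some $t<t_0$ has $\gamma(\mi^t)\le2^{1-\eta/2}\le2-\delta_0$. Start from $w=\mi^t$. Call the words $w\mi^i$ and $w\pl\mi^i$, for $0\le i<r$, the \emph{candidates} of $w$. As long as some candidate $w'$ has $\gamma(w')\le\gamma(w)-\lambda$, replace $w$ by $w'$.

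There are at most $2/\lambda$ replacements, so all words that we examine have length at most $t_0+R$. We always have $\gamma(w)\le2-\delta_0$. Thus, by (i) and (ii), every candidate satisfies $H_{w'}\ge\delta_0H_w-2e$. By~\eqref{eq:error}, this is at least $\delta_0H_w/2$ provided that $H_w\ge c_1h$. It follows by induction that every current word and every candidate has entropy at least $c_1h$.

Now let $w$ be the final word. By (iii), $u\ge H_{w\pl\mi^{r-1}}\ge\delta_0H_w/2\ge c_1h$. Write $\gamma=\gamma(w)$ and $\delta=2-\gamma\ge\delta_0$. Since $e\le\lambda H_w$, we have $\gamma\ge1-\lambda$ and $H_{w\pl}\ge(\delta-\lambda)H_w$. Every candidate has growth rate above $\gamma-\lambda$, and so for $0\le i<r$,
\begin{equation}\label{eq:lower}
H_{w\pl\mi^i}\ge(\gamma-\lambda)^i(\delta-\lambda)H_w\ge\big(\gamma^i\delta-O_r(\lambda)\big)H_w\enspace.
\end{equation}
By (i) and (iii), $H_{w\mi^{i+1}}\le2H_{w\mi^i}-H_{w\pl\mi^i}$. Since $2\gamma^i-\gamma^i\delta=\gamma^{i+1}$, induction on $i$ using~\eqref{eq:lower} yields $H_{w\mi^i}\le(\gamma^i+O_r(\lambda))H_w$ for $0\le i<r$. Applying (i) to the candidate $w\mi^{r-1}$, we get
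\begin{equation*}
u\le\big(2-\gamma(w\mi^{r-1})\big)H_{w\mi^{r-1}}\le(\delta+\lambda)H_{w\mi^{r-1}}\le\big(\gamma^{r-1}\delta+O_r(\lambda)\big)H_w\enspace.
\end{equation*}
Together with~\eqref{eq:lower}, this gives $u-H_{w\pl\mi^{r-1}}\le O_r(\lambda)H_w\le O_r(\lambda/\delta_0)\,u$, which is at most $\tau u$ when $C_1$ is large enough.
\end{proof}

Fix this word $w$, and take pairs $(Z_v,T_v)$ for $w$ on $2^r$ disjoint blocks indexed by $v\in\{0,1\}^r$. Define
\begin{equation*}
T=(T_v)_v,\qquad S=\sum_vZ_v,\qquad\Omega=(S,T),\qquad U_i=\sum_{v\,:\,v_i=1}Z_v\quad(1\le i\le r)\enspace.
\end{equation*}
The sums $Z_v+Z_{v'}$, taken over the edges $vv'$ of the cube in direction $i$, determine $S$ and every $U_k$ with $k\ne i$. The entropy of $U_i$ given these sums and $T$ is $H_{w\pl\mi^{r-1}}$. Therefore
\begin{equation}\label{eq:indep}
H(U_i\mid\Omega)=u\enspace,\qquad H\big(U_i\mid\Omega,(U_k)_{k\ne i}\big)\ge(1-\tau)u\enspace.
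\end{equation}
So the $U_i$ are almost independent given $\Omega$. Nevertheless, their sums have bounded entropy.

\begin{claim}\label{claim:bounded}
For $1\le s\le r$, the entropy $\varphi(s)=H(U_1+\dots+U_s\mid\Omega)$ is at most $mu$.
\end{claim}

\begin{proof}
For $A\subseteq\{0,1\}^r$ let $Z_A=\sum_{v\in A}Z_v$. By exchangeability, $H(Z_A\mid T)=f(|A|)$ for some function $f$. By~\eqref{eq:chain}, two disjoint collections of the $Z_v$ have mutual information at most $e$ given $T$. Let $\alpha,\beta,\zeta$ be sums over three disjoint sets. Conditioning on $T$ throughout, we have
\begin{equation*}
H(\alpha+\beta+\zeta)-H(\beta+\zeta)\le I(\alpha;\alpha+\beta+\zeta)\le I(\alpha;\alpha+\zeta)+I(\alpha,\zeta;\beta)\le H(\alpha+\zeta)-H(\zeta)+2e\enspace.
\end{equation*}
Let $\zeta$ have $a\le2^{r-1}$ terms, and let $\alpha$ and $\beta$ have $2^{r-1}-a$ terms each. We obtain $f(a)+f(2^r-a)\le2f(2^{r-1})+2e$.

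Now $H(Z_A\mid\Omega)=H(Z_A,S-Z_A\mid T)-f(2^r)$. This is at most $f(|A|)+f(2^r-|A|)-f(2^r)$. For $Z_A=U_1$, the same identity gives $u\ge2f(2^{r-1})-f(2^r)-e$. Hence $H(Z_A\mid\Omega)\le u+3e$ for every $A$.

Finally, the group is annihilated by $m$, so
\begin{equation*}
U_1+\dots+U_s=\sum_{b=1}^{m-1}b\cdot Z_{A_b}\enspace,\qquad A_b=\{v:v_1+\dots+v_s\equiv b\pmod m\}\enspace.
\end{equation*}
Thus $\varphi(s)\le(m-1)(u+3e)$, which is at most $mu$ by~\eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
By Claim~\ref{claim:bounded} and telescoping, some power of two $s\le r/2$ has $\varphi(2s)-\varphi(s)\le mu/\rho$. Put $X=U_1+\dots+U_s$ and $X'=U_{s+1}+\dots+U_{2s}$. By symmetry both have entropy $\varphi(s)$ given $\Omega$, and~\eqref{eq:indep} gives $I(X;X'\mid\Omega)\le r\tau u$. So in Lemma~\ref{lem:coset} we have
\begin{equation*}
C_*\Delta\le C_*(3r\tau+2m/\rho)\,u\le u/4\enspace.
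\end{equation*}
Let $\cC\ni X$ be the random coset from that lemma. Then $\cC'=\cC-(U_2+\dots+U_s)$ contains $U_1$, and $\E\log|\cC'|\le mu+u/4\le2mu$. Since $I(U_1,\dots,U_r;\cC\mid\Omega)=I(X;\cC\mid\Omega)\le u/4$, we also have
\begin{equation*}
H(U_1\mid\cC')\ge H(U_1\mid\cC,\Omega,U_2,\dots,U_r)\ge(1-\tau)u-u/4\ge u/2\enspace.
\end{equation*}

It remains to translate $U_1$ into a level set. Recall that $U_1=\sum_{i\in P}Y_i$ for some index set $P$. Given $U_1$, sample $L$ from the conditional law of $\sum_{i\notin P}Y_i$, independently of $\cC'$. Then $U_1+L\in\Lambda_e$ always, and $I(U_1,\cC';L)=I(U_1;L)\le e$. Thus $H(U_1\mid\cC',L)\ge u/2-e$. Given $\cC'$ and $L$, the point $U_1+L$ lies in $(\cC'+L)\cap\Lambda_e$. Consequently,
\begin{equation*}
\E\left[\log|(\cC'+L)\cap\Lambda_e|-\frac1{8m}\log|\cC'+L|\right]\ge\frac u2-e-\frac u4\ge ch\enspace.
\end{equation*}
Some value of $\cC'+L$ is therefore the required coset.
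\end{proof}

\subsection{Proof of Proposition~\ref{prop:dense}}\label{sec:boost}

Let $\eta=(\log N)^{-1/3}\le1/2$, and take $K$ and $c$ from Lemma~\ref{lem:growth}. Set $Q_1=C_0N^{2\eta}K/c$, where $C_0=C_0(m)$ is sufficiently large. Then $Q_1=2^{O((\log N)^{2/3})}$.

\paragraph{Choosing the level:}
Choose an integer $j_1\ge j$ maximizing $\log|\Lambda_{j_1}|/j_1^{1-\eta}$, and let $h_1=\log|\Lambda_{j_1}|$. We have $N\ge h_1\ge(j_1/j)^{1-\eta}\log|\Lambda_j|$. Hence $j_1/j\le N^2$, and
\begin{equation*}
h_1/j_1\ge N^{-2\eta}\log|\Lambda_j|/j\ge C_0KM/c\enspace.
\end{equation*}
By maximality, $\log|\Lambda_{Kj_1+1}|\le(2K)^{1-\eta}h_1$. So Lemma~\ref{lem:growth} applies at level $j_1$ and gives a coset $x+V$. Write $h_V(i)=\log|V\cap\Lambda_i|$ and $j_2=2Kj_1+3\le4Kj_1$. By Lemma~\ref{lem:closure}(b),
\begin{equation}\label{eq:inV}
h_V(j_2)\ge\frac{\log|V|}{8m}+ch_1-j_2\ge\frac{\log|V|}{8m}+\Big(\frac{C_0}4-1\Big)Mj_2\enspace.
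\end{equation}

\paragraph{Increasing the density:}
Let $\theta=1/(100C_*)$. Choose an integer $J\ge j_2$ maximizing $h_V(J)/J^\theta$, and let $h_2=h_V(J)$. By~\eqref{eq:inV}, $(J/j_2)^\theta\le h_2/h_V(j_2)\le8m$. Thus $J=O(j_2)$, and for large $C_0$ inequality~\eqref{eq:inV} gives $h_2\ge3MJ/\theta$. By maximality, $h_V(2J+1)\le3^\theta h_2\le(1+2\theta)h_2$.

Apply Lemma~\ref{lem:closure}(c) to the restriction of $g$ to $V$, at level $J$ and with two variables $X,X'$. The error parameter is $2J+1\le\theta h_2$. In Lemma~\ref{lem:coset}, with constant $\Omega$, we therefore have
\begin{equation*}
\Delta\le3\theta h_2+2(1+2\theta)h_2-2(1-\theta)h_2=9\theta h_2\enspace.
\end{equation*}
The resulting random coset satisfies $H(X\mid\cC)\ge(1-\theta-0.09)h_2\ge0.9h_2$ and $\E\log|\cC|\le H(X\mid\cC)+0.09h_2$. Since $X\in\cC\cap\Lambda_J$,
\begin{equation*}
\E\left[\log|\cC\cap\Lambda_J|-\tfrac12\log|\cC|\right]\ge\tfrac12H(X\mid\cC)-0.045h_2\ge0.4h_2\ge MJ\enspace.
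\end{equation*}
Some value of $\cC$ proves the proposition. \qed

\section{The Spectrum of a Spread Distribution}

\begin{definition}
Let $0<\kappa\le1$. A distribution $p$ on a group $W$ is \emph{$\kappa$-spread} if $p(\cC)\le(|\cC|/|W|)^\kappa$ for every coset $\cC\subseteq W$. Its $j$-th spectrum is $\Spec_j(p)=\{\chi\in\widehat W:|\hat p(\chi)|^2\ge2^{-j}\}$.
\end{definition}

\begin{theorem}\label{thm:spectrum}
There is $Q=2^{O((\log N)^{2/3})}$ such that every $\kappa$-spread distribution $p$ and every integer $j\ge1$ satisfy
\begin{equation*}
\log|\Spec_j(p)|\le Qj/\kappa\enspace.
\end{equation*}
\end{theorem}

Spreadness enters only through the next observation.

\begin{claim}\label{claim:average}
If $p$ is $\kappa$-spread on $W$, then the average of $|\hat p|^2$ over any coset $\cC\subseteq\widehat W$ is at most $|\cC|^{-\kappa}$.
\end{claim}

\begin{proof}
Let $\cC$ be the coset of $V$ containing $\chi_0$. The average equals $\E_{x,x'\sim p}\big[\chi_0(x-x')\cdot1_{V^\perp}(x-x')\big]$, where $V^\perp\le W$ is the annihilator of $V$. This subgroup has index $|V|$, so each of its cosets has probability at most $|V|^{-\kappa}$.
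\end{proof}

For $\kappa=1/2$, the theorem follows at once from Proposition~\ref{prop:dense}. This case plays the role of Chang's lemma in the argument of~\cite{GSS24}, and gives a Bogolyubov lemma with $N^{o(1)}$ summands.

\begin{lemma}[Probabilistic Bogolyubov lemma for spread sets]\label{lem:bogolyubov}
Let $D=\lceil2Q_1\rceil$ and $k=2D$. If $q$ is $1/2$-spread on a group $V$, and $y_1,y_1',\dots,y_k,y_k'$ are independent samples from $q$, then for every $v\in V$,
\begin{equation*}
\Pr\Big[\sum_{i=1}^k(y_i-y_i')=v\Big]\le\frac{2^k}{|V|}\enspace.
\end{equation*}
\end{lemma}

\begin{proof}
We first show that $|\Spec_j(q)|\le2^{Dj}$ for all $j\ge1$. Otherwise, Proposition~\ref{prop:dense} with $g=|\hat q|^2$ and $M=2$ gives a coset $\cC$ on which the average of $g$ is at least $2^{-J}\cdot|\cC|^{-1/2}2^{2J}>|\cC|^{-1/2}$. This contradicts Claim~\ref{claim:average}. By Fourier inversion, $|V|$ times the probability in question is therefore at most
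\begin{equation*}
\sum_\chi|\hat q(\chi)|^{2k}\le|\Spec_1(q)|+\sum_{j\ge1}|\Spec_{j+1}(q)|\,2^{-jk}\le2^D+\sum_{j\ge1}2^{D(1-j)}\le2^D+2\le2^k\enspace.\qedhere
\end{equation*}
\end{proof}

For small $\kappa$, the density supplied by Proposition~\ref{prop:dense} is too low to contradict Claim~\ref{claim:average} directly. We use Lemma~\ref{lem:bogolyubov} to carry the large Fourier coefficients from the dense set to a whole subgroup.

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Let $g=|\hat p|^2$ and $M=\log|\Lambda_j|/(Q_1j)$. We show that $M\le3D/\kappa$, so that $Q=3DQ_1$ works. We may assume that $M\ge1$. Take $J$ from Proposition~\ref{prop:dense}, and let $x+V$ be a coset $\cC$ maximizing $|\cC\cap\Lambda_J|/|\cC|^{1/2}$. The maximum is at least $2^{MJ}$, so $|V|\ge2^{2MJ}$.

Put $A=(x+V)\cap\Lambda_J$. By maximality, the uniform distribution on $A-x$ is $1/2$-spread in $V$. Let $y_i,y_i'$ be independent and uniform in $A$, and note that the shift $x$ cancels in $y_i-y_i'$. Lemma~\ref{lem:closure}(a), Lemma~\ref{lem:bogolyubov} and Claim~\ref{claim:average} give, in this order,
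\begin{equation*}
2^{-2kJ}\le\E\,g\Big(\sum_{i=1}^k(y_i-y_i')\Big)\le2^k\,\E_{v\in V}\,g(v)\le2^k|V|^{-\kappa}\le2^{k-2\kappa MJ}\enspace.
\end{equation*}
Hence $2\kappa MJ\le3kJ$, that is, $M\le3D/\kappa$.
\end{proof}

\section{Approximate Duality}

We can now deduce the first theorem, whose statement we recall.

\DUALITY*

\begin{proof}
Let $N=\max(256,n\log m)$. If $\ell>N$, the most likely pair $(x,y)$ has measure at least $2^{-2N}\ge2^{-2\sqrt{\ell N}}$, and we are done. Otherwise, set $\kappa=\sqrt{\ell/N}\le1$ and $\epsilon=2^{-\ell}$.

\paragraph{Restricting the first vector:}
Choose a complex number $\zeta$ of modulus $1$ with $\zeta\,\E\,\omega^{\ip{x,y}}\ge\epsilon$, and let
\begin{equation*}
A_0=\big\{x:\mathrm{Re}\big(\zeta\,\E_{y\sim\nu}\,\omega^{\ip{x,y}}\big)\ge\epsilon/2\big\}\enspace.
\end{equation*}
Then $\mu(A_0)\ge\epsilon/2$. Let $x_0+W$ be a coset $\cC$ maximizing $\mu(A_0\cap\cC)/|\cC|^\kappa$, and put $A_1=A_0\cap(x_0+W)$. Comparison with the whole group gives $\mu(A_1)\ge(\epsilon/2)2^{-\kappa N}$. Let $p$ be the law of $x-x_0$, where $x\sim\mu$ is conditioned to lie in $A_1$. By maximality, $p$ is $\kappa$-spread on $W$.

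\paragraph{Restricting the second vector:}
Each $y$ defines a character $\chi_y(z)=\omega^{\ip{z,y}}$ of $W$. Since $A_1\subseteq A_0$, we have $\E_{y\sim\nu}|\hat p(\chi_y)|\ge\epsilon/2$. So with probability at least $\epsilon/4$ we have $|\hat p(\chi_y)|\ge\epsilon/4$, in which case $\chi_y\in\Spec_j(p)$ for $j=\lceil2\ell\rceil+4\le7\ell$. By Theorem~\ref{thm:spectrum}, there is a single character $\chi$ such that $B_1=\{y:\chi_y=\chi\}$ satisfies $\nu(B_1)\ge(\epsilon/4)2^{-7Q\ell/\kappa}$.

\paragraph{The rectangle:}
Fix $y_0\in B_1$. On $A_1\times B_1$ we have $\ip{x-x_0,y-y_0}=0$, that is,
\begin{equation*}
\ip{x,y}=\ip{x,y_0}+\ip{x_0,y}-\ip{x_0,y_0}\enspace.
\end{equation*}
Obtain $A\subseteq A_1$ and $B\subseteq B_1$ by fixing the most likely values of $\ip{x,y_0}$ and $\ip{x_0,y}$. Then $A\times B$ is monochromatic, and
\begin{equation*}
\mu(A)\nu(B)\ge\frac{\epsilon^2}{8m^2}\cdot2^{-\kappa N-7Q\ell/\kappa}\ge2^{-O(Q\sqrt{\ell N})}\enspace.
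\end{equation*}
Since $N=O(n)$, the theorem follows.
\end{proof}

The exponent $1/2$ is known to be a barrier. We include a short example for completeness.

\begin{proposition}\label{prop:tight}
For $n=d^2$ there is a distribution $\mu$ on $\F_2^n$ with $\bias(\mu,\mu)\ge1/2$ for which every monochromatic rectangle has measure at most $9\cdot2^{-\sqrt n}$.
\end{proposition}

\begin{proof}
Let $\mu$ be the law of $a\otimes b$ for uniform $a,b\in\F_2^d$. Then $\ip{a\otimes b,a'\otimes b'}=\ip{a,a'}\ip{b,b'}$ equals $1$ with probability at most $1/4$. The indicator of this event is $(1-s_1-s_2+s_1s_2)/4$, where $s_1=(-1)^{\ip{a,a'}}$ and $s_2=(-1)^{\ip{b,b'}}$. By Parseval's identity and Cauchy--Schwarz (Lindsey's lemma), each of $s_1,s_2,s_1s_2$ has average at most $(2^d\beta)^{-1/2}$ in absolute value on a rectangle of measure $\beta$. On a monochromatic rectangle the indicator has average $0$ or $1$, so $3(2^d\beta)^{-1/2}\ge1$.
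\end{proof}

\section{Matching Vector Families}

\MATCHING*

\begin{proof}
For a set $S$ of indices and $a\in\Z_m$, let $M_a[S]$ be the matrix $(a\ip{u_i,v_j})_{i,j\in S}$. Let $\sigma_a(S)$ be the logarithm of the order of the group generated by its rows. Then $\sigma_a(S)\le n\log m$, and $\sigma_a$ does not increase when $S$ shrinks. Let $L$ be the bound in Theorem~\ref{thm:duality} for $\ell=\log(2m)$. We describe a step that can be applied whenever $|S|\ge2m$.

By the matching property,
\begin{equation*}
\sum_{a\in\Z_m}\E_{i,j\in S}\,\omega^{a\ip{u_i,v_j}}=\frac m{|S|}\le\frac12\enspace.
\end{equation*}
Every $a$ with $\sigma_a(S)=0$, including $a=0$, contributes $1$. Hence some $a$ with $\sigma_a(S)>0$ contributes a term of absolute value at least $1/(2m)$. Fix this $a$. There are two cases.

\paragraph{Case $\sigma_a(S)<2\log m$:}
The matrix $M_a[S]$ has fewer than $m^2$ distinct rows. Let $S'$ index a set of at least $|S|/m^2$ equal rows. For $i,j\in S'$, the entry $(i,j)$ equals the entry $(j,j)$, which is $0$. So $\sigma_a(S')=0$.

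\paragraph{Case $\sigma_a(S)\ge2\log m$:}
Apply Theorem~\ref{thm:duality} to the laws of $au_i$ and $v_j$ for uniform $i,j\in S$. We get $P,P'\subseteq S$, each of size at least $2^{-L}|S|$, such that $M_a[S]$ is constant on $P\times P'$. Project the group generated by the rows of $M_a[S]$ onto the coordinates in $P'$. The image has order at least $2^{\sigma_a(P')}$. The rows indexed by $P$ generate a subgroup of order at least $2^{\sigma_a(P)}$, whose image has order at most $m$. Thus the kernel has order at least $2^{\sigma_a(P)}/m$, and
\begin{equation*}
\sigma_a(P)+\sigma_a(P')\le\sigma_a(S)+\log m\le\tfrac32\sigma_a(S)\enspace.
\end{equation*}
So one of $P,P'$ is a set $S'$ with $\sigma_a(S')\le\frac34\sigma_a(S)$.

\medskip

Start from the set of all $t$ indices, and replace $S$ by $S'$ until $|S|<2m$. Each value of $a$ is used $O(\log n)$ times in the second case and at most once in the first. Each step shrinks $S$ by a factor of at most $m^22^L$. Therefore $\log t\le\log(2m)+O(L\log n)$, which proves the theorem.
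\end{proof}

\begin{thebibliography}{GGMT25}

\bibitem[AGGS22]{AGGS22} V.~R. Asadi, A.~Golovnev, T.~Gur and I.~Shinkar. Worst-case to average-case reductions via additive combinatorics. In \emph{STOC}, 2022.

\bibitem[ALWZ21]{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Annals of Mathematics}, 2021.

\bibitem[Ar{\i}09]{Ari09} E.~Ar{\i}kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Transactions on Information Theory}, 2009.

\bibitem[AY20]{AY20} E.~Abbe and M.~Ye. Reed--Muller codes polarize. \emph{IEEE Transactions on Information Theory}, 2020.

\bibitem[BDL14]{BDL14} A.~Bhowmick, Z.~Dvir and S.~Lovett. New bounds for matching vector families. \emph{SIAM Journal on Computing}, 2014.

\bibitem[BLR14]{BLR14} E.~Ben-Sasson, S.~Lovett and N.~Ron-Zewi. An additive combinatorics approach relating rank to communication complexity. \emph{Journal of the ACM}, 2014.

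\bibitem[BR15]{BR15} E.~Ben-Sasson and N.~Ron-Zewi. From affine to two-source extractors via approximate duality. \emph{SIAM Journal on Computing}, 2015.

\bibitem[DGY11]{DGY11} Z.~Dvir, P.~Gopalan and S.~Yekhanin. Matching vector codes. \emph{SIAM Journal on Computing}, 2011.

\bibitem[Efr12]{Efr12} K.~Efremenko. 3-query locally decodable codes of subexponential length. \emph{SIAM Journal on Computing}, 2012.

\bibitem[Fei26]{Fei26} Y.~Fei. Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma. arXiv:2611.38354, 2026.

\bibitem[GGMT24]{GGMT24} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao. Marton's conjecture in abelian groups with bounded torsion. arXiv:2404.02244, 2024.

\bibitem[GGMT25]{GGMT25} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao. On a conjecture of Marton. \emph{Annals of Mathematics}, 2025.

\bibitem[Gro00]{Gro00} V.~Grolmusz. Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs. \emph{Combinatorica}, 2000.

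\bibitem[GSS24]{GSS24} A.~Gola, I.~Shinkar and H.~Singh. Matrix multiplication reductions. arXiv preprint, April 2024.

\bibitem[HKL26]{HKL26} K.~Hosseini, Z.~Kelley and S.~Lovett. Improvements and barriers on the Bogolyubov--Ruzsa theorem. arXiv:2612.03344, 2026.

\bibitem[KM23]{KM23} Z.~Kelley and R.~Meka. Strong bounds for 3-progressions. In \emph{FOCS}, 2023.

\bibitem[Lov14]{Lov14} S.~Lovett. Recent advances on the log-rank conjecture in communication complexity. arXiv:1403.8106, 2014.

\bibitem[Lov17]{Lov17} S.~Lovett. Additive combinatorics and its applications in theoretical computer science. \emph{Theory of Computing Graduate Surveys}, 2017.

\bibitem[NW95]{NW95} N.~Nisan and A.~Wigderson. On rank vs.\ communication complexity. \emph{Combinatorica}, 1995.

\end{thebibliography}

\end{document}
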